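\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inr}{inr}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ss}{\mathbb S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Spectral gap for hyperbolic surfaces of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the hyperbolic surfaces, of arbitrary topology, whose resolvent continues across the continuous spectrum with bounds that are uniform along the convex core. They are exactly the surfaces whose convex core has finite inradius. Each has an essential spectral gap and a resolvent bound with logarithmic loss, and the constants depend only on the inradius. We also prove continuation theorems for infinitely generated Kleinian groups in all dimensions.
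\end{abstract}

\maketitle

\section{Introduction}

The resolvent of a geometrically finite hyperbolic manifold continues meromorphically across the continuous spectrum \cite{MM,GZ,GM}. For convex cocompact surfaces, Bourgain--Dyatlov \cite{BD} proved that the continuation is holomorphic in a strip at high frequency. These theorems rest on Fredholm theory, which is not available when the group is infinitely generated. For such groups one has to ask first whether the resolvent continues at all, and then whether there is a gap. We are not aware of an earlier criterion for either property. In this paper we settle both questions for surfaces, in the operator norm with a weight measuring the distance to the convex core.

Let $\HH=\HH^{d+1}$ and $X=\Gamma\backslash\HH$, where $\Gamma$ is any non-elementary torsion-free discrete group of orientation preserving isometries. Let $\Lambda\subset\Ss^d$ be its limit set and $\Cc\subset\HH$ the convex hull of $\Lambda$. The function $r=\dist(\cdot,\Cc)$ descends to $X$, and $\{r=0\}$ is the convex core. The \emph{inradius} $\inr(X)\in[0,\infty]$ is the supremum of the radii of balls contained in $\Cc$. Put
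\[
P=-\Delta-d^2/4,\qquad R(\lambda)=(P-\lambda^2)^{-1},\qquad \Im\lambda>0,\ \Re\lambda\ne0 .
\]

\begin{thm}\label{t:1}
Suppose $d=1$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\inr(X)<\infty$.
\item For some $\lambda_0>0$ and every compact $I\subset(\lambda_0,\infty)$, the operators $\one_{r=0}R(\lambda)\one_{r=0}$ are uniformly bounded on $L^2(X)$ for $\Re\lambda\in I$, $0<\Im\lambda\le1$.
\item For every $\lambda_0>0$ there are $\beta,C>0$ such that $e^{-r}R(\lambda)e^{-r}:L^2(X)\to L^2(X)$ continues holomorphically to $\{|\Re\lambda|>\lambda_0,\ \Im\lambda>-\beta\}$, and for $|\Re\lambda|>\lambda_0$, $|\Im\lambda|<\beta$,
\begin{equation}\label{e:main}
\|e^{-r}R(\lambda)e^{-r}\|_{L^2\to L^2}\le C|\lambda|^{-1+12\max(0,-\Im\lambda)}\log(2+|\lambda|).
\end{equation}
\end{enumerate}
The constants $\beta,C$ depend only on $\lambda_0$ and on an upper bound for $\inr(X)$.
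\end{thm}

For example, glue infinitely many pairs of pants, with cuff lengths in a compact subset of $(0,\infty)$, and attach funnels to the free cuffs. Condition (i) holds if every pair of pants is a bounded number of steps away from a funnel. No periodicity is needed. Theorem~\ref{t:1} also gives information in finite type: a convex cocompact surface has a resonance-free region $\{|\Re\lambda|>\lambda_0,\ \Im\lambda>-\beta\}$ that depends on its inradius but not on its genus.

To state the result in higher dimensions, identify $\Ss^d$ with $\RR^d\cup\{\infty\}$. We call $\Lambda$ \emph{$\nu$-porous on circles} if, for every M\"obius map $g$, every segment $J\subset\RR^d$ contains a point $x$ with $B(x,\nu|J|)\cap g\Lambda=\varnothing$.

\begin{thm}\label{t:2}
Let $d\ge1$.
\begin{enumerate}[(a)]
\item Suppose $\inr(X)\le D_0<\infty$ and let $I\subset\RR\setminus\{0\}$ be a compact interval. Then $e^{-r}R(\lambda)e^{-r}$ continues to a bounded holomorphic family on a complex neighbourhood of $I$. The neighbourhood and the bound depend only on $d,D_0,I$.
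\item If $\Lambda$ is $\nu$-porous on circles, then statement {\rm(iii)} of Theorem~\ref{t:1} holds, with constants depending only on $d,\nu,\lambda_0$.
\end{enumerate}
\end{thm}

We do not treat the threshold $\lambda=0$. For $d\ge2$ we do not decide whether finite inradius alone gives the gap in (b).

The proof has three parts. Convexity of $\Cc$ bounds an outgoing solution by its norm near the core (\S\ref{s:rad}). At bounded frequencies this norm is controlled by the flux at infinity and unique continuation (\S\ref{s:low}). At high frequencies it is controlled by the fractal uncertainty principle (\S\ref{s:high}). Both arguments are carried out in $\HH$ around one base point and then averaged over base points in $X$. This averaging takes the place of compactness of the core, and no pseudodifferential calculus on $X$ is needed.

The spectral theory of infinite-area surfaces goes back to Patterson \cite{Pa} and Lax--Phillips \cite{LP}. Dyatlov--Zahl \cite{DZa} reduced the gap for convex cocompact quotients to a fractal uncertainty principle, which was proved by Bourgain--Dyatlov \cite{BD} on the line and by Cohen \cite{Co} for line porous sets in $\RR^d$. Our use of the intertwining operator in \S\ref{s:high} follows \cite{DZa,DZw}. Using work of Vacossin \cite{Vac}, Tao \cite{Ta} obtained a gap and a logarithmic resolvent bound for even asymptotically hyperbolic surfaces of negative curvature. He also obtained a gap for convex cocompact groups whose limit set contains no round circle. See \cite{Wa} for metrics that are not even and \cite{CD} for explicit gaps. In all of these works the trapped set is compact. Estimates that are uniform over families of covers of one fixed surface appear in \cite{OW,Na,So,FGW}. Conjugating by the outgoing phase in order to work on fixed spaces is an idea of Vasy \cite{Va1,Va2}. Radiation estimates based on a convex escape function are developed in \cite{IS}.

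\section{Geometric and analytic preliminaries}

We write $\|\cdot\|$ for the $L^2$ norm and, for instance, $\|\cdot\|_{r<L}$ for the norm on $\{r<L\}\subset X$. Constants depend on $\Gamma$ only through $D_0$ or $\nu$. Functions on $X$ are identified with their lifts to $\HH$. If $K(\gamma o,\gamma z)=K(o,z)$ for all $\gamma\in\Gamma$, and $K$ is nonnegative or integrable on $\Gamma\backslash(\HH\times\HH)$, then
\begin{equation}\label{e:unfold}
\int_X\int_\HH K(o,z)\,dz\,do=\int_X\int_\HH K(o,z)\,do\,dz .
\end{equation}
In the ball model, $p(z,b)=(1-|z|^2)/|z-b|^2$ is the Poisson kernel, $|\cdot|$ is the Euclidean norm and $d(\cdot,\cdot)$ is the hyperbolic distance.

\subsection{The convex hull}
Let $\pi:\HH\to\Cc$ be the nearest point projection.

\begin{lem}\label{l:geo}
\begin{enumerate}
\item On $\{r>0\}$ the function $r$ is locally $C^{1,1}$, $|\nabla r|=1$, and almost everywhere
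$\tanh r\,|\xi_\perp|^2\le\nabla^2r(\xi,\xi)\le\coth r\,|\xi_\perp|^2$,
where $\xi_\perp$ is the part of $\xi$ orthogonal to $\nabla r$.
\item If $r(o)\le L$, then $d(o,\pi z)\le d(o,z)-r(z)+2L+2$ for all $z$.
\item Each $q\in\partial\Cc$ is the vertex of an open cone of half-angle $\pi/4$ on which $d(q,z)\le r(z)+1$.
\item In the ball model with any origin, $\min_{b\in\Lambda}|w-b|\le4e^{r(w)}(1-|w|)$ for all $w\in\HH$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At $z$, the function $r$ is touched from above by $d(\cdot,\pi z)$. It is touched from below by the signed distance to the hyperplane through $\pi z$ orthogonal to $[\pi z,z]$. These two functions have the stated Hessians.

(2) The triangle $z,\pi z,\pi o$ has an angle of at least $\pi/2$ at $\pi z$. Hence $\cosh d(z,\pi o)\ge\cosh r(z)\cosh d(\pi z,\pi o)$, and so $d(z,\pi o)\ge r(z)+d(\pi z,\pi o)-\log4$.

(3) Take the cone about the outer normal of a supporting hyperplane $\Pi$ at $q$. There $\sinh r(z)\ge\sinh d(z,\Pi)\ge2^{-1/2}\sinh d(q,z)$.

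(4) Let $w'=\pi w$ and $s=d(0,w')$. Since $w'\in\Cc$, some $b\in\Lambda$ is seen from $w'$ at an angle $\vartheta\le\pi/2$ with the outward radial direction. Then $p(w',b)=\cosh s+\sinh s\cos\vartheta\ge\cosh s$, which gives $|w'-b|\le1-|w'|^2$. Now use $1-|w'|^2\le e^{r(w)}(1-|w|^2)$ and $|w-w'|^2=(1-|w|^2)(1-|w'|^2)\sinh^2(r(w)/2)$.
\end{proof}

The next lemma uses a compactness argument like the one in the appendix of \cite{Ta}.

\begin{lem}\label{l:por}
If $d=1$ and $\inr(X)\le D_0$, then $\Lambda$ is $\nu(D_0)$-porous on circles. In any dimension, if $\Lambda$ is $\nu$-porous on circles, then $\inr(X)\le D_0(d,\nu)$.
\end{lem}

\begin{proof}
Closed sets $\Lambda_j$ converge to $\Ss^d$ in the Hausdorff metric if and only if their hulls contain balls about the origin with radii tending to infinity. This gives the second statement. If the first fails, there are $\nu_j\to0$ and sets $\Lambda_j$, with hulls of inradius at most $D_0$, that are not $\nu_j$-porous on circles. After a M\"obius map, $\Lambda_j$ comes within $2\nu_j^{1/2}$ of every point of $[-\nu_j^{-1/2},\nu_j^{-1/2}]$. Then $\Lambda_j\to\Ss^1$, a contradiction.
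\end{proof}

\subsection{Fractal uncertainty principle}
A set $A\subset\RR^d$ is \emph{$\nu$-porous on balls} from scale $\delta$ to $1$ if every ball of diameter $s\in(\delta,1)$ contains a point $x$ with $B(x,\nu s)\cap A=\varnothing$. It is \emph{$\nu$-porous on lines} if the same holds for segments of length $s$. Let $\mathcal F_\delta$ be the operator with kernel $\delta^{-d/2}e^{-2\pi ix\cdot y/\delta}$. We use the following theorem, which is \cite[Theorem 1.1]{Co} and is due to \cite{BD} for $d=1$.

\begin{prop}\label{p:fup}
Let $\nu>0$. There are $\beta_0,C>0$, depending only on $d,\nu$, such that the following holds for $0<\delta<1/100$. If $A\subset[-1,1]^d$ is $\nu$-porous on balls and $B\subset[-1,1]^d$ is $\nu$-porous on lines, both from scale $\delta$ to $1$, then $\|\one_A\mathcal F_\delta\one_B\|\le C\delta^{\beta_0}$.
\end{prop}

Let $A(\delta)$ denote the $\delta$-neighbourhood of $A$. Suppose that $A,B$ have bounded diameter and are $\nu$-porous, on balls and on lines respectively, from scale $0$ to $1$. Then $A(\nu\delta/2)$ and $B(\nu\delta/2)$ are $\nu/2$-porous from scale $\delta$ to $1$. Covering by translates of these sets gives, with a new $\beta_0\in(0,1)$,
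\begin{equation}\label{e:fup}
\|\one_{A(\delta')}\mathcal F_\delta\one_{B(\delta')}\|\le C(\delta'/\delta)^{2d}\delta^{\beta_0},\qquad\delta\le\delta'\le1 .
\end{equation}

For $\kappa\in C^\infty(\RR)$ vanishing near $0$ and $k\ge1$, define an operator on $L^2(\Ss^d)$ by
\[
\mathcal B_kf(b)=k^{d/2}\int_{\Ss^d}\kappa(|b-b'|)\,|b-b'|^{-d+2ik}f(b')\,db' .
\]

\begin{lem}\label{l:fio}
If $\Lambda$ is $\nu$-porous on circles, there are $\varrho\in(0,1)$ and $\gamma,C>0$, depending only on $d,\nu,\kappa$, such that $\|\one_{\Lambda(k^{-\varrho})}\mathcal B_k\one_{\Lambda(k^{-\varrho})}\|\le Ck^{-\gamma}$.
\end{lem}

\begin{proof}
We follow the localization argument of \cite[\S4]{BD}; see \cite{KM} for its use in higher dimensions. Put $h=1/k$ and $\delta=h^{1/2}$, which we may assume small. A partition of unity and stereographic projection reduce the claim to a bound for $\one_{A(Ch^\varrho)}T\one_{B(Ch^\varrho)}$. Here $A,B$ are bounded pieces of a M\"obius image of $\Lambda$, and $T$ has kernel $h^{-d/2}e^{i\Phi(x,y)/h}a(x,y)$, where $\Phi=2\log|x-y|$ and $a$ is smooth with small support off the diagonal. The matrix $\partial_x\partial_y\Phi$ is invertible.

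Choose $0\le\chi\le1$ equal to $1$ on $A(\delta^\varrho)$ and supported in $A(2\delta^\varrho)$, with derivatives of order $j$ bounded by $C_j\delta^{-\varrho j}$. The kernel of $T^*\chi^2T$ is $\Oc(h^\infty)$ for $|y-y'|\ge\delta$, because each integration by parts in $x$ gains $h\delta^{-\varrho}/|y-y'|\le\delta^{1-\varrho}$. It therefore suffices to bound $\chi T\one_{B(Ch^\varrho)\cap Q}$ uniformly over cubes $Q$ of side $\delta$.

Write $y=y_0+\delta y'$, where $y_0$ is the centre of $Q$. Then
\[
\Phi(x,y)/h=\Phi(x,y_0)/h+\partial_y\Phi(x,y_0)\cdot y'/\delta+\Psi(x,y'),
\]
with $\Psi$ bounded in $C^\infty$. Expand $e^{i\Psi}a$, cut off in $y'$, in a Fourier series in $y'$, and take $-\partial_y\Phi(x,y_0)/2\pi$ as the new $x$ variable. The operator becomes a rapidly convergent sum of copies of $\mathcal F_\delta$ composed with bounded multiplications. Porosity on balls survives this change of variable, and $(B-y_0)/\delta$ is porous on lines. So \eqref{e:fup} applies with $\delta'=C\delta^{2\varrho-1}$ and gives the bound $C\delta^{\beta_0-4d(1-\varrho)}$. Take $\varrho=1-\beta_0/8d$.
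\end{proof}

We fix $\kappa$ as in the next lemma.

\begin{lem}\label{l:int}
There are a function $\kappa$ and bounded numbers $c_k$ such that, uniformly for $d(0,z)\le1$,
\[
p(z,\cdot)^{d/2-ik}=c_k\,\mathcal B_k\big(p(z,\cdot)^{d/2+ik}\big)+\Oc_{L^\infty}(k^{-\infty}).
\]
\end{lem}

\begin{proof}
For $\Re s>d/2$, M\"obius covariance and evaluation at $z=0$ give
\[
\int_{\Ss^d}|b-b'|^{2s-2d}p(z,b')^s\,db'=2^{2s-d}\pi^{d/2}\frac{\Gamma(s-d/2)}{\Gamma(s)}\,p(z,b)^{d-s}.
\]
At $s=d/2+ik$ the constant on the right has modulus comparable to $k^{-d/2}$. Let $1-\kappa(|b-b'|)$ be supported so close to the diagonal that $t=|b-b'|\,p(z,b')^{1/2}$ is a radial coordinate there. Its contribution to the integral has the form $\int_0^\infty t^{2s-d-1}A(t)\,dt$, where $A$ is smooth on $[0,\infty)$, compactly supported and independent of $s$. Repeated integration by parts continues this to $s=d/2+ik$ and shows that it is $\Oc(k^{-\infty})$ there.
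\end{proof}

\subsection{Unique continuation at infinity}
Results of the following kind are due to Mazzeo \cite{Ma}. We give a direct proof of the local statement that we need.

\begin{lem}\label{l:rel}
Let $\lambda\in\RR\setminus\{0\}$, and let $\Omega\subset\HH$ be a connected open set that contains $\{|x|<1,\ 0<y<1\}$ in some half-space coordinates. If $u\in L^2(\Omega)$ and $(P-\lambda^2)u=0$, then $u=0$.
\end{lem}

\begin{proof}
For $\phi\in C_c^\infty(\{|x|<1\})$ put $w_\phi(y)=y^{-(d-1)/2}\int u(x,y)\phi(x)\,dx$. Then
\[
w_\phi''+(\tfrac14+\lambda^2)y^{-2}w_\phi=-w_{\Delta_x\phi},\qquad\|w_\phi/y\|_{L^2(0,1)}\le\|u\|\,\|\phi\| .
\]
No nonzero combination of the homogeneous solutions $y^{1/2\pm i\lambda}$ lies in $yL^2(0,1)$. Hence
\[
|w_\phi(y)|=\Big|\int_0^y(yt)^{1/2}\,\frac{\sin(\lambda\log(y/t))}{\lambda}\,w_{\Delta_x\phi}(t)\,dt\Big|\le\int_0^y(yt)^{1/2}\log(y/t)\,|w_{\Delta_x\phi}(t)|\,dt .
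\]
The last integral operator maps $yL^2$ to functions that are $\Oc(y^{5/2})$, and it maps $y^{2j+1/2}$ to $(2j+2)^{-2}y^{2j+5/2}$. Iterating $n$ times gives
\[
|w_\phi(y)|\le C(n!)^{-2}y^{2n+1/2}\|u\|\,\|\Delta_x^n\phi\| .
\]
Let $\phi_0\in C_c^\infty(\{|x|<1/2\})$, and let $\omega$ be a smooth even probability density supported in $\{|x|<1/4\}$. Let $\phi_n$ be the convolution of $\phi_0$ with $n$ copies of $n^d\omega(n\,\cdot)$. Then $\supp\phi_n\subset\{|x|<3/4\}$ and $\|\Delta_x^n\phi_n\|\le(Cn^2)^n\|\phi_0\|$. The $n$-fold convolution has variance $\Oc(1/n)$, so $\phi_n\to\phi_0$ in $L^2$. Thus $w_{\phi_0}(y)=0$ for $y<y_0$, with $y_0$ independent of $\phi_0$. So $u$ vanishes on an open set, and it is real analytic.
\end{proof}

\section{Outgoing solutions without compactness}

Fix $\lambda_0>0$ and $0<\alpha\le1/8$, on which constants may depend. From now on
\[
\lambda=\mu+i\tau,\qquad\mu\ge\lambda_0,\qquad|\tau|\le\alpha .
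\]
Let $\rho=\theta(r)$, where $\theta$ is smooth, constant on $[0,1]$, and $\theta(s)=s$ for $s\ge2$. Put $Dv=\nabla v+\frac d2v\nabla\rho$, and define the Banach spaces
\[
\Xc=\{v\in H^2_{\rm loc}(X):\ e^{-\alpha r}v,\ e^{r/2}Dv,\ e^{r/2}Pv\in L^2\},\qquad\Yc=e^{-r/2}L^2(X),
\]
with the norms given by these weighted $L^2$ norms. We study
\begin{equation}\label{e:Pl}
\begin{split}
P_\lambda v&:=e^{-i\lambda\rho}(P-\lambda^2)e^{i\lambda\rho}v\\
&=Pv-2i\lambda\nabla\rho\cdot Dv-i\lambda(\Delta\rho-d|\nabla\rho|^2)v+\lambda^2(|\nabla\rho|^2-1)v .
\end{split}
\end{equation}
By Lemma~\ref{l:geo}(1), the last two coefficients are $\Oc(e^{-2r})$. So $P_\lambda:\Xc\to\Yc$ is a polynomial in $\lambda$ whose coefficients are bounded uniformly in $X$. Given $v$, we always write
\[
g=P_\lambda v,\qquad u=e^{i\lambda\rho}v,\qquad f=(P-\lambda^2)u=e^{i\lambda\rho}g .
\]
On $\{r>2\}$ we put $\Sc u=(\partial_r+\frac d2-i\lambda)u=e^{i\lambda r}\nabla r\cdot Dv$.

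Since $X$ is complete, $\int\dv W=0$ for every vector field $W\in W^{1,1}_{\rm loc}$ with $|W|,\dv W\in L^1$. This justifies all integrations by parts below.

\subsection{Radiation estimates}\label{s:rad}

\begin{lem}\label{l:mult}
Let $c>0$, and let $\varphi=\varphi(r)$ be Lipschitz with $\varphi(0)=0$ and $c-2\tau\le\varphi'\le1-c$. If $v\in H^2_{\rm loc}$ and $e^\varphi Dv,\ e^\varphi g,\ e^{\varphi-2r}v\in L^2$, then
\[
\|e^\varphi Dv\|\le C_c\big(\|e^\varphi g\|+\mu\|e^{\varphi-2r}v\|\big).
\]
\end{lem}

\begin{proof}
On $\{r>2\}$ let $w=e^{dr/2}v$ and $\sigma=i\lambda-d/2$. Then $\nabla w=e^{dr/2}Dv$ and
\[
\Delta w=-2\sigma\partial_rw-\sigma(\Delta r-d)w-e^{dr/2}g .
\]
For $W=e^{2\varphi-dr}\big(\Re(\partial_r\bar w\,\nabla w)-\frac12|\nabla w|^2\nabla r\big)$ we have
\[
\begin{split}
e^{dr-2\varphi}\dv W={}&\Re(\partial_r\bar w\,\Delta w)+\nabla^2r(\nabla w,\nabla\bar w)-\tfrac12\Delta r\,|\nabla w|^2\\
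&+(\varphi'-\tfrac d2)\big(|\partial_rw|^2-|\nabla_\perp w|^2\big).
\end{split}
\]
Inserting the equation and Lemma~\ref{l:geo}(1), we obtain
\[
\begin{split}
\dv W={}&e^{2\varphi-dr}\big((\varphi'+2\tau)|\partial_rw|^2+(1-\varphi')|\nabla_\perp w|^2\big)\\
&+e^{2\varphi}\,\Oc\big(e^{-2r}|Dv|^2+|Dv|(|g|+\mu e^{-2r}|v|)\big).
\end{split}
\]
The first line is at least $ce^{2\varphi}|Dv|^2$, and it absorbs the first error term for $r>L$ if $L=L(c)$ is large. Integrating against a cutoff that vanishes for $r<L$ and equals $1$ for $r>L+1$ gives the claim with an additional term $C\|Dv\|_{r<L+1}$ on the right. Finally, pairing $(P-\lambda^2)u=f$ with $u$ times the square of a cutoff in $r$ gives $\|Dv\|_{r<L+1}\le C(\mu\|v\|_{r<L+2}+\|g\|_{r<L+2})$.
\end{proof}

We also use the flux identity. If $m=m(r)$ is Lipschitz and constant on $\{r\le2\}$, then
\begin{equation}\label{e:flux}
\dv\big(m\Im(\bar u\nabla u)\big)=m'\big(\mu|u|^2+\Im(\bar u\,\Sc u)\big)-m\big(2\mu\tau|u|^2+\Im(\bar uf)\big).
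\end{equation}

\begin{prop}\label{p:rad}
There are $C,L_0$, depending only on $d,\alpha,\lambda_0$, such that for all $v\in\Xc$,
\begin{equation}\label{e:rad}
N(v):=\|e^{-\alpha r}v\|+\mu^{-1}\|e^{r/2}Dv\|\le C\big(\mu^{-1}\|g\|_\Yc+\|v\|_{r<L_0}\big).
\end{equation}
Moreover, $\|v\|_\Xc\le C(\mu^2N(v)+\|g\|_\Yc)$.
\end{prop}

\begin{proof}
Lemma~\ref{l:mult} with $\varphi=r/2$ and $c=1/4$ gives
\begin{equation}\label{e:r1}
\|e^{r/2}Dv\|\le C\big(\|g\|_\Yc+\mu\|e^{-\alpha r}v\|\big).
\end{equation}
Let $L\ge2$. Integrate \eqref{e:flux} with $m=\zeta e^{2(\tau-\alpha)r}$, where $\zeta$ increases linearly from $0$ to $1$ on $[L,L+1]$. The terms containing $\zeta\mu|u|^2$ add up to $-2\alpha\mu\zeta e^{-2\alpha r}|v|^2$. By the Cauchy--Schwarz inequality,
\[
\mu\|e^{-\alpha r}v\|_{r>L}\le C\big(\|Dv\|_{r>L}+\|g\|+\mu\|v\|_{r<L+1}\big),
\]
with $C$ independent of $L$. Since $\|Dv\|_{r>L}\le e^{-L/2}\|e^{r/2}Dv\|$, combining this with \eqref{e:r1} for large $L$ proves \eqref{e:rad}. The last statement follows from \eqref{e:Pl}.
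\end{proof}

\begin{lem}\label{l:onto}
If $0<\tau\le\alpha$ and $g\in\Yc$, then $v=e^{-i\lambda\rho}R(\lambda)e^{i\lambda\rho}g$ lies in $\Xc$. In particular $P_\lambda$ is onto.
\end{lem}

\begin{proof}
We have $f\in L^2$, so $u,\nabla u\in L^2$, and hence $e^{-\tau r}v,\ e^{-\tau r}Dv\in L^2$. Apply Lemma~\ref{l:mult} with $c=\tau$, and with $\varphi'=1/2$ for $r<K$ and $\varphi'=-\tau$ for $r>K$. Since $\varphi\le r/2$, the right side is bounded as $K\to\infty$. Thus $e^{r/2}Dv\in L^2$, and \eqref{e:Pl} gives $Pv\in\Yc$.
\end{proof}

\subsection{Bounded frequencies}\label{s:low}

\begin{prop}\label{p:low}
Let $I\subset[\lambda_0,\infty)$ be compact and $\inr(X)\le D_0$. Then $\|v\|_\Xc\le C\|P_\lambda v\|_\Yc$ for all $\lambda\in I$ and $v\in\Xc$, with $C$ depending only on $d,\alpha,\lambda_0,D_0,I$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:rad}, it suffices to bound $\|v\|_{r<L_0}$. If this is impossible, there are manifolds $X_j$ with $\inr(X_j)\le D_0$, numbers $\lambda_j\to\lambda$ in $I$, and functions $v_j$ with
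\[
\|v_j\|_{r<L_0}=1,\qquad\|g_j\|_\Yc\le1/j .
\]
Here $|u_j|=|v_j|$, and $N(v_j)\le C$ by \eqref{e:rad}.

\smallskip
\noindent\textbf{Step 1: The flux is small.}
Integrate \eqref{e:flux} with $m$ decreasing linearly from $1$ to $0$ on $[K,K+1]$, where $K\ge2$. This gives
\[
\|u_j\|^2_{K<r<K+1}\le C\Big(\|\Sc u_j\|^2_{K<r<K+1}+\int|u_jf_j|\Big)\le C(e^{-K}+1/j).
\]
Summing over $K<j$, we see that $Q_j=\one_{r<j}|u_j|^2+j^2|f_j|^2$ satisfies $\int_{X_j}Q_j\le C$.

\smallskip
\noindent\textbf{Step 2: Choose a base point.}
Let $L=L_0+D_0+1$. For $o\in\HH$ put
\[
\mathcal U(o)=\{z\in\HH:\ d(o,z)\le r(z)+2L+2\}.
\]
By Lemma~\ref{l:geo}(2), for each $z$ the set of $o$ with $r(o)<L_0+1$ and $z\in\mathcal U(o)$ lies in a ball of fixed radius about $\pi z$. So \eqref{e:unfold} gives
\[
\int_{\{r<L_0+1\}}\int_{\mathcal U(o)}Q_j\,dz\,do\le C,\qquad\int_{\{r<L_0+1\}}\int_{B(o,1)}|u_j|^2\,dz\,do\ge C^{-1},
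\]
where the outer integrals are taken in $X_j$. Hence there is $o_j$ with $r(o_j)<L_0+1$ such that, after multiplying $u_j$ by a constant,
\begin{equation}\label{e:base}
\int_{B(o_j,1)}|u_j|^2=1,\qquad\int_{\mathcal U(o_j)}Q_j\le C .
\end{equation}

\smallskip
\noindent\textbf{Step 3: Pass to the limit.}
Since $\inr(X_j)\le D_0$, there is a boundary point $q_j$ of the hull with $d(o_j,q_j)\le L$. Let $\Omega_j$ be the union of $B(q_j,L+2)$ and the cone of Lemma~\ref{l:geo}(3) at $q_j$. Then $B(o_j,2)\subset\Omega_j\subset\mathcal U(o_j)$. Applying isometries, we may assume that $q_j=q$ and $\Omega_j=\Omega$ do not depend on $j$.

We have $r\le d(q,\cdot)$, so any compact set lies in $\{r<j\}$ for large $j$. By \eqref{e:base}, $u_j$ is bounded in $L^2_{\rm loc}(\Omega)$ and $f_j\to0$ in $L^2(\Omega)$. By elliptic estimates, a subsequence converges in $L^2_{\rm loc}(\Omega)$ to a solution of $(P-\lambda^2)u=0$. The first part of \eqref{e:base} shows that $u\ne0$, and the second part shows that $u\in L^2(\Omega)$. This contradicts Lemma~\ref{l:rel}.
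\end{proof}

\section{High frequencies}\label{s:high}

In this section $\Lambda$ is $\nu$-porous on circles, $h=1/\mu$ is small and $\ell=\log(1/h)$. Fix $\psi\in C_c^\infty((\frac12,2);[0,1])$ equal to $1$ near $1$. Let $\psi(h\sqrt P)$ vanish on the negative spectrum of $P$, and put
\[
U(t)=\exp\big(-ith(P-h^{-2})/2\big).
\]

\subsection{Waves leave the core}

\begin{prop}\label{p:leave}
With $\gamma$ as in Lemma~\ref{l:fio},
\[
\|\one_{r\le\ell+1}\,U(12\ell)\,\psi(h\sqrt P)^2\,\one_{r\le\ell+1}\|_{L^2(X)\to L^2(X)}\le Ch^\gamma .
\]
\end{prop}

\begin{proof}
Let $t=6\ell$ and $M(k)=e^{-ith(k^2-h^{-2})/2}\psi(h|k|)$ for $k\in\RR$, with $M=0$ on $i\RR$. The operator between the cutoffs is $M(\sqrt P)^2$, and $M(\sqrt P)$ is symmetric for the bilinear pairing. So it suffices to show
\begin{equation}\label{e:bil}
\Big|\int_XM(\sqrt P)f_1\cdot M(\sqrt P)f_2\Big|\le Ch^\gamma
\end{equation}
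for $f_1,f_2$ of norm one supported in $\{r\le\ell+1\}$.

\smallskip
\noindent\textbf{Step 1: Lift to $\HH$.}
Let $\widehat M(s)=\int e^{isk}M(k)\,dk$. By nonstationary phase, $\widehat M(s)=\Oc((h/|s|)^\infty)$ for $|s|\ge3t$. Take an even $\zeta\in C_c^\infty((-4,4))$ equal to $1$ on $[-3,3]$, and put
\[
M_1(k)=\frac1{2\pi}\int\widehat M(s)\zeta(s/t)\cos(sk)\,ds .
\]
Then $M_1-M=\Oc(h^\infty)$ on $\RR$. The same holds at $k=i\sigma$ with $|\sigma|\le d/2$. Indeed, $M_1(i\sigma)$ is the pairing of $M$ with the Fourier transform of $\zeta(s/t)\cosh(\sigma s)/2\pi$, and this transform is $\Oc(te^{2dt}h^\infty)$ on $\supp M$. Therefore $M_1(\sqrt P)=M(\sqrt P)+\Oc(h^\infty)$, both on $L^2(X)$ and on $L^2(\HH)$.

Put $a_j=M_1(\sqrt P)f_j$. Fix $o\in\HH$ and a smooth nonzero radial cutoff $\chi_o\ge0$ supported in $B(o,1)$, with a profile independent of $o$. Let $F_j=\one_{B(o,4t+1)}f_j\in L^2(\HH)$. Finite speed of propagation for $\cos(s\sqrt P)$ gives
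\begin{equation}\label{e:lift}
\chi_oa_j=G_j+\Oc_{L^2}(h^\infty)\|F_j\|,\qquad G_j:=\chi_oM(\sqrt{P_\HH})F_j ,
\end{equation}
where $P_\HH$ denotes $P$ acting on $L^2(\HH)$.

\smallskip
\noindent\textbf{Step 2: The waves come from the limit set.}
Use the ball model with origin $o$. We recall the Helgason transform \cite[Chapter III]{He},
\[
\Hc F(k,b)=\int_\HH F(z)\,p(z,b)^{d/2+ik}\,dz .
\]
It is an isometry from $L^2(\HH)$ to $L^2((0,\infty)\times\Ss^d,\omega(k)\,dk\,db)$, where $\omega(k)=c_d|\Gamma(\frac d2+ik)/\Gamma(ik)|^2$ is a symbol of order $d$. It turns $P_\HH$ into multiplication by $k^2$, and it is inverted by integration against $p(z,b)^{d/2-ik}$. Thus, dropping the index $j$,
\begin{gather}
\Hc G(k,b)=\int_0^\infty\!\!\int_{\Ss^d}M(k')\,\Hc F(k',b')\,I(k,b,k',b')\,\omega(k')\,db'dk',\label{e:HG}\\
I(k,b,k',b')=\int\chi_o(z)\,p(z,b)^{d/2+ik}\,p(z,b')^{d/2-ik'}\,dz .\notag
\end{gather}

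The gradient of $\log p(z,b)$ is the unit vector pointing to $b$. So for $k\ge0$ and $k'\in(\mu/2,2\mu)$, the phase of $I$ has gradient of size comparable to $|k-k'|+\mu|b-b'|$. Each higher derivative is bounded by a constant times this quantity. Hence
\begin{equation}\label{e:I}
I=\Oc\big((1+|k-k'|+\mu|b-b'|)^{-\infty}\big).
\end{equation}
Also $|\Hc F|\le h^{-C}\|F\|$. It follows that $\Hc G(k,b)=\Oc((k+\mu)^{-\infty})\|F\|$ for $k>0$ outside $[\mu/4,4\mu]$.

Fix $\varrho'\in(\varrho,1)$. We claim that
\begin{equation}\label{e:supp}
\Hc G(k,b)=\Oc(h^\infty)\|F\|\qquad\text{for }k\in[\mu/4,4\mu],\ b\notin\Lambda(h^{\varrho'}).
\end{equation}
By \eqref{e:I}, we may restrict \eqref{e:HG} to $|b-b'|\le h^{\varrho'}/2$, so that $b'\notin\Lambda(h^{\varrho'}/2)$. For such $b'$ and $w\in\supp F$ we have $\log p(w,b')\le2\ell$. Otherwise $1-|w|\le|w-b'|\le2h^2$, and Lemma~\ref{l:geo}(4) with $r(w)\le\ell+1$ would give $b'\in\Lambda(Ch)$.

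Now write $\Hc F$ and $I$ as integrals in $w$ and $z$, and integrate first in $k'$. The amplitude is $\psi(hk')\omega(k')$, and the phase has derivative
\[
-thk'+\log p(w,b')-\log p(z,b')\le-3\ell+2\ell+1\le-1 .
\]
Its second derivative is $-6\ell h$, so each integration by parts gains $\Oc(\ell h)$. The remaining integrations cost a fixed power of $h^{-1}$. This proves \eqref{e:supp}.

\smallskip
\noindent\textbf{Step 3: Apply the uncertainty principle and average.}
By the Plancherel formula,
\[
\int_\HH G_1G_2=\int_0^\infty\!\!\int_{\Ss^d}\Hc G_1(k,b)\,\Hc G_2(-k,b)\,\omega(k)\,db\,dk .
\]
By Step 2 we may restrict to $k\in[\mu/4,4\mu]$. There Lemma~\ref{l:int} gives
\[
\Hc G_2(-k,\cdot)=c_k\mathcal B_k\Hc G_2(k,\cdot)+\Oc(h^\infty)\|G_2\| .
\]
By \eqref{e:supp}, both $\Hc G_j(k,\cdot)$ may be cut off to $\Lambda(k^{-\varrho})$. Porosity on circles is M\"obius invariant, so Lemma~\ref{l:fio} applies with constants independent of $o$. Using the Plancherel formula again, and then \eqref{e:lift}, we get
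\[
\Big|\int_\HH\chi_o^2a_1a_2\Big|\le Ch^\gamma\|\chi_oa_1\|\,\|\chi_oa_2\|+\Oc(h^\infty)\|F_1\|\,\|F_2\| .
\]
We integrate this over $o\in X$. By \eqref{e:unfold}, there is an absolute constant $c=c(d)>0$ with
\[
\int_X\int_\HH\chi_o^2a_1a_2\,dz\,do=c\int_Xa_1a_2,\qquad\int_X\|\chi_oa_j\|^2do=c\|a_j\|^2,\qquad\int_X\|F_j\|^2do\le h^{-C}.
\]
The Cauchy--Schwarz inequality now gives \eqref{e:bil}.
\end{proof}

\subsection{The estimate in a strip}
We now take $\alpha=\min(\gamma/20,1/60)$, which depends only on $d$ and $\nu$. Write $\tau_-=\max(0,-\tau)$.

\begin{prop}\label{p:high}
There is $C_0$ such that for $\mu\ge C_0$, $|\tau|\le\alpha$ and $v\in\Xc$,
\[
N(v)\le C\mu^{-1+12\tau_-}\log\mu\,\|P_\lambda v\|_\Yc .
\]
\end{prop}

\begin{proof}
We turn $u$ into an approximate solution of a Schr\"odinger equation by cutting it off along an outgoing front. Write $N=N(v)$. By the definition of $N$, for $K\ge2$,
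\begin{equation}\label{e:size}
\|u\|_{r<K}\le Ce^{2\alpha K}N,\qquad\|\Sc u\|_{r>K}\le Ch^{-1}e^{-K/4}N,\qquad\|f\|\le C\|g\|_\Yc .
\end{equation}
Let $\eta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0\le t\le T:=12\ell$ put $u_t=\eta(r-\ell-t)u$. This function lies in the domain of $P$, and $\partial_tu_t=-\eta'u$. Since $\partial_ru=(i\lambda-\frac d2)u+\Sc u$, we have
\[
(P-\lambda^2)u_t=\eta f+2i\lambda\partial_tu_t-2\eta'\Sc u-\big(\eta'(\Delta r-d)+\eta''\big)u .
\]
Substituting $\lambda=\mu+i\tau$, we get
\begin{equation}\label{e:sch}
(P-\mu^2)u_t-2i\mu(\partial_t+\tau)u_t=E_t,\qquad E_t=\eta f-2\eta'\Sc u+\Oc(1)\one_{r<13\ell+1}u .
\end{equation}
We have $r\ge\ell$ on $\supp\eta'$, and $26\alpha<1/2$. So \eqref{e:size} gives
\[
h\|E_t\|\le C\big(h\|g\|_\Yc+h^{1/4}N\big).
\]
The function $1-\psi^2$ vanishes near $1$. Hence \eqref{e:sch} at $t=0$ gives
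\[
\|(1-\psi(h\sqrt P)^2)u_0\|\le Ch^2\|(P-\mu^2)u_0\|\le C\big(h\|g\|_\Yc+h^{1/4}N\big).
\]

By Duhamel's formula for \eqref{e:sch},
\[
u_T=e^{-\tau T}U(T)u_0+\frac{ih}2\int_0^Te^{-\tau(T-t)}U(T-t)E_t\,dt .
\]
For small $h$ we have $u_T=u$ on $\{r<L_0\}$. The function $u_0$ is supported in $\{r\le\ell+1\}$, and $\|u_0\|\le Ch^{-2\alpha}N$. Proposition~\ref{p:leave} and unitarity of $U$ therefore give
\[
\|v\|_{r<L_0}\le Ch^{-12\tau_-}\Big(\big(h^{\gamma-2\alpha}+\ell h^{1/4}\big)N+\ell h\|g\|_\Yc\Big).
\]
Since $14\alpha<\gamma$ and $12\alpha<1/4$, the coefficient of $N$ tends to $0$ as $h\to0$. Inserting this in \eqref{e:rad} and absorbing that term completes the proof.
\end{proof}

\section{Proof of the continuation and the resolvent bound}

Complex conjugation exchanges $\lambda$ and $-\bar\lambda$, so we only consider $\Re\lambda>0$.

Let $V\subset\{\mu>0,\ |\tau|<\alpha\}$ be a connected open set that meets $\{\tau>0\}$. Suppose that $\|v\|_\Xc\le C\|P_\lambda v\|_\Yc$, locally uniformly for $\lambda\in V$. The set of $\lambda\in V$ at which $P_\lambda$ is invertible is then open and closed. It is nonempty by Lemma~\ref{l:onto}. So $P_\lambda^{-1}$ exists and is holomorphic on $V$. By Lemma~\ref{l:onto} again, for $\lambda\in V$ with $\tau>0$,
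\begin{equation}\label{e:cont}
e^{-r}R(\lambda)e^{-r}=\big(e^{-r+i\lambda\rho}\big)\,P_\lambda^{-1}\,\big(e^{-r-i\lambda\rho}\big).
\end{equation}
The outer factors are holomorphic families of bounded operators $\Xc\to L^2$ and $L^2\to\Yc$. Thus \eqref{e:cont} continues the weighted resolvent to $V$.

\begin{proof}[Proof of Theorem~\ref{t:2}]
(a) Take $\alpha=1/8$. The derivative $\partial_\lambda P_\lambda:\Xc\to\Yc$ is bounded uniformly in $X$ for $\lambda$ in compact sets. So the estimate of Proposition~\ref{p:low} persists, with twice the constant, on a neighbourhood $V$ of $I$ that depends only on $d,D_0,I$. Now apply \eqref{e:cont}.

(b) Take $\alpha$ and $C_0$ as in Proposition~\ref{p:high}. That proposition and the last statement of Proposition~\ref{p:rad} give the required estimate for $\mu\ge C_0$. By Lemma~\ref{l:por}, the inradius is bounded in terms of $d,\nu$. As in (a), the estimate then also holds near $[\lambda_0,C_0]$. So we can take $V=\{\mu>\lambda_0,\ |\tau|<\beta\}$ with $\beta=\beta(d,\nu,\lambda_0)>0$. Since $\|e^{-r+i\lambda\rho}v\|\le CN(v)$, the bound \eqref{e:main} follows from \eqref{e:cont}, using Proposition~\ref{p:high} for $\mu\ge C_0$ and the estimate near $[\lambda_0,C_0]$ otherwise.
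\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Lemma~\ref{l:por} and Theorem~\ref{t:2}(b) show that (i) implies (iii), with the stated dependence of the constants. Statement (iii), together with the spectral theorem for $\Im\lambda\ge\beta$, implies (ii). Proposition~\ref{p:nec} below shows that (ii) implies (i).
\end{proof}

\appendix
\section{Necessity of finite inradius}

The following lower bound completes the proof of Theorem~\ref{t:1}. It also shows that the hypothesis of Theorem~\ref{t:2}(a) is necessary whenever the injectivity radius is bounded below.

\begin{prop}\label{p:nec}
Suppose that $d=1$, or that the injectivity radius of $X$ is bounded below on the core. For every sufficiently large $k$ there is $c>0$ with the following property. If $S\ge1$ and $\inr(X)>S+2$, then
\[
\|\one_{r=0}R(\lambda)\one_{r=0}\|\ge cS\quad\text{for some $\lambda$ with }\Re\lambda\in[k/4,3k],\ 0<\Im\lambda\le1 .
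\]
\end{prop}

\begin{proof}
Let $z_0\in X$ be the image of the centre of a ball of radius $S+2$ in $\Cc$. We first find $f\in C_c^\infty(B(z_0,2))$ with $\|f\|=1$ and $\|(-\Delta-k^2)f\|\le Ck$, where $C$ does not depend on $z_0$ or $k$.

Fix a small $\varepsilon_0>0$. If the injectivity radius at $z_0$ is at least $\varepsilon_0$, take a multiple of $e^{iks}\phi(s)$, with $s=d(z_0,\cdot)$ and $\phi\in C_c^\infty((\varepsilon_0/2,\varepsilon_0))$. Otherwise $d=1$. By the thick--thin decomposition, $z_0$ then lies on the circle $s=s_0$ of an embedded piece $\{|s-s_0|<1\}$ of a collar or a cusp. The metric there is $ds^2+j(s)^2d\vartheta^2$, with $\vartheta\in\RR/\mathbb Z$, $|j'/j|\le1$ and $j(s_0)\le1$. In this case take a multiple of $e^{iks}\phi(s-s_0)$ with $\phi\in C_c^\infty((-1,1))$.

For large $k$, the spectral measure of $f$ with respect to $A=\sqrt{-\Delta}$ gives mass at least $1/2$ to $[k/2,2k]$. Choose an even Schwartz function $q\ge0$ with $q\ge1$ on $[-1,1]$ and $\supp\widehat q\subset[-1,1]$. For $\xi\in J=[k/2-1,2k+1]$ put
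\[
f_\xi=\big(q(S(A-\xi))+q(S(A+\xi))\big)f,\qquad\Pi_\xi=\one_{[\xi-1/S,\,\xi+1/S]}(A).
\]
By finite speed of propagation, $f_\xi$ is supported in $B(z_0,S+2)\subset\{r=0\}$. By the spectral theorem,
\[
\int_J\|f_\xi\|^2\,d\xi\le C/S,\qquad\int_J\|\Pi_\xi f_\xi\|^2\,d\xi\ge1/S .
\]
So $\|\Pi_\xi f_\xi\|^2>\|f_\xi\|^2/2C$ for some $\xi\in J$. Define $\lambda$ in the first quadrant by $\lambda^2+d^2/4=\xi^2+i/S$. It lies in the stated range if $k$ is large. On the range of $\Pi_\xi$ we have $|A^2-\xi^2|\le5k/S$, and hence
\[
\Im\langle R(\lambda)f_\xi,f_\xi\rangle\ge\frac{S}{25k^2+1}\,\|\Pi_\xi f_\xi\|^2\ge cS\|f_\xi\|^2 .\qedhere
\]
\end{proof}

\end{document}
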